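\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Trapped and chaotic blowup]{On trapped and chaotic blowup for the mass-critical Hartree equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the focusing mass-critical Hartree equation in $\R^3$. We show that $N$ concentrating ground states can follow any Lyapunov regular orbit of the inverse-square $N$-body problem which is bounded, ends in total collision, or expands parabolically, provided the mutual distances stay comparable. This gives global solutions whose solitons never separate, move periodically or chaotically, and concentrate at an exponential rate. It also gives finite time blowup with a chaotic pattern. The proof uses a conserved quadratic form for the linearized flow which agrees with the mass away from the solitons.
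\end{abstract}

\maketitle

\section{Introduction}

\noindent We study the focusing Hartree equation
\begin{equation}\label{main}
i\partial_tu=-\Delta u-V(|u|^2)u\quad\text{in }\R^{1+3},\qquad V(f)=|x|^{-2}*f .
\end{equation}
It is the second order member of the mass-critical family $i\partial_tu=|\nabla|^\alpha u-(|x|^{-\alpha}*|u|^2)u$ considered by Cho, Hwang, Kwon and Lee \cite{chkl}. The equation is locally well-posed in $\Sigma=\{u\in H^1:xu\in L^2\}$. It conserves the mass $\|u\|_{L^2}^2$ and the energy
\[
E(u)=\frac12\int|\nabla u|^2-\frac14\int V(|u|^2)|u|^2 .
\]
We fix a ground state $Q$ and put $M=\|Q\|_{L^2}^2$. Thus $Q$ is a positive, radially decreasing Schwartz function, $-\Delta Q+Q=V(Q^2)Q$, $E(Q)=0$, and $E\ge0$ on functions of mass $M$ (see \cite{mvs} and \cite[Section 2]{mmz}).

Glassey's identity \cite{gl}
\begin{equation}\label{virial}
\frac{d^2}{dt^2}\|xu(t)\|_{L^2}^2=16E(u)
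\end{equation}
forces blowup when the energy is negative. For radial solutions this argument was extended to $\alpha=1$ by Fr\"ohlich and Lenzmann \cite{fl} and to other orders in \cite{chkl}. It shows that a singularity forms, but does not describe it. At mass $M$ the dynamics is rigid: a solution which does not scatter is a soliton or its pseudo-conformal image \cite{mmz}. At larger mass the long range of the potential matters. One expects well separated ground states to move as point masses, which for \eqref{main} means
\begin{equation}\label{nbody}
\ddot x_j=-4M\sum_{k\ne j}\frac{x_j-x_k}{|x_j-x_k|^4},\qquad 1\le j\le N .
\end{equation}

The question is which classical orbits are followed by true solutions for all time. Krieger, Martel and Rapha\"el \cite{kmr} realized hyperbolic and parabolic two-body orbits for the Newtonian Hartree equation in $\R^3$, and Wu \cite{wu1} treated $N$ bodies. For the mass-critical equation in $\R^4$, G\'omez, Schmid and Wu \cite{gsw} and Schmid and Wu \cite{sw} realized hyperbolic, parabolic and mixed orbits, and deduced collision blowup at the rate $(T^*-t)^{-1}$. In all these global solutions the mutual distances tend to infinity. For bounded orbits we know only of results on finite time intervals, such as \cite{wu2}. For the cubic NLS in $\R^2$, Martel and Rapha\"el \cite{mr} found strongly interacting bubbles which separate and give $\|\nabla u(t)\|_{L^2}\sim\log t$.

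The purpose of this paper is to realize the trapped dynamics of \eqref{nbody}, including its chaotic part. Let $x(t)$, $0\le t<T^*\le\infty$, be an orbit with $N\ge2$ and $\sum_jx_j=0$. Set
\[
r(t)^2=\sum_j|x_j(t)|^2,\qquad \tau(t)=\int_0^tr(s)^{-2}\,ds .
\]
We call the orbit \emph{confined} if $\min_{j\ne k}|x_j-x_k|\gtrsim r$ and $\tau(t)\to\infty$ as $t\to T^*$. By the Lagrange--Jacobi identity, $r^2$ is a polynomial of degree at most two. So a confined orbit is bounded, or ends in total collision, or expands like $t^{1/2}$. In each case $-r^3\ddot r$ is a constant $\omega^2$ with $\omega\ge0$, and $X(\tau)=x(t)/r(t)$ solves
\begin{equation}\label{nbody2}
X_j''=\omega^2X_j-4M\sum_{k\ne j}\frac{X_j-X_k}{|X_j-X_k|^4},\qquad \tau\ge0 .
\end{equation}
We call the orbit \emph{regular} if the linearization of \eqref{nbody2} along $X$, written as a first order system, is Lyapunov regular. This means that it has a basis of solutions $\xi_l$, with dual basis $\xi_l^*$, and there are numbers $\chi_l$ such that for every $\delta>0$
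\begin{equation}\label{regular}
|\xi_l(\tau)|\lesssim_\delta e^{(\chi_l+\delta)\tau},\qquad |\xi_l^*(\tau)|\lesssim_\delta e^{(-\chi_l+\delta)\tau}.
\end{equation}
No stability of the orbit is required.

Given functions $z_j(t)$, $\lambda_j(t)>0$ and $\gamma_j(t)$, we define a unitary operator by
\[
\T_jf(x)=\lambda_j^{-3/2}f\Big(\frac{x-z_j}{\lambda_j}\Big)\exp i\Big(\gamma_j+\frac{\dot z_j}2\cdot(x-z_j)+\frac{\dot\lambda_j}{4\lambda_j}|x-z_j|^2\Big).
\]
The scales of the bubbles will be governed by the linear equations
\begin{equation}\label{hill}
\ddot\ell_j=\frac{4M}3\Big(\sum_{k\ne j}|x_j-x_k|^{-4}\Big)\ell_j .
\end{equation}
Along a confined orbit each of them has a positive solution with $\ell_j/r\to0$, unique up to a constant factor.

\begin{theorem}\label{thm1}
Let $x(t)$ be a regular confined orbit, and let $\ell_j$ be positive solutions of \eqref{hill} with $\ell_j/r\to0$. Then there are a solution $u\in C([t_0,T^*);\Sigma)$ of \eqref{main} of mass $NM$ and functions $z_j,\lambda_j,\gamma_j$ such that, as $t\to T^*$,
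\[
\Big\|u(t)-\sum_{j=1}^N\T_jQ\Big\|_\Sigma\to0,\qquad \frac{|z_j-x_j|}{r}\to0,\qquad\frac{\lambda_j}{\ell_j}\to1 .
\]
Moreover, $\|\nabla u(t)\|_{L^2}\sim\max_j\ell_j(t)^{-1}\to\infty$.
\end{theorem}

We state the consequences for infinite and for finite time blowup separately.

\begin{theorem}\label{thm2}
Let $x(t)$, $t\ge0$, be a regular bounded orbit which stays away from collisions. Then there are a solution $u\in C([t_0,\infty);\Sigma)$ and constants $0<\kappa\le\kappa'$ such that, as $t\to\infty$,
\[
|u(t)|^2-M\sum_j\delta_{x_j(t)}\rightharpoonup0,\qquad e^{\kappa t}\lesssim\|\nabla u(t)\|_{L^2}\lesssim e^{\kappa't}.
\]
This applies to every collision-free orbit which is periodic modulo rotations. It also applies to almost every orbit with respect to any invariant probability measure having compact support in the collision-free phase space. For $N=3$ there is such a measure which is ergodic and has positive entropy.
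\end{theorem}

\begin{theorem}\label{thm3}
{\rm(i)} For every orbit as in Theorem \ref{thm2} there is a solution $u\in C([t_0,0);\Sigma)$ such that, as $t\to0^-$,
\[
|t|^3|u(t,|t|\,\cdot\,)|^2-M\sum_j\delta_{x_j(1/|t|)}\rightharpoonup0,\qquad
\frac{e^{\kappa/|t|}}{|t|}\lesssim\|\nabla u(t)\|_{L^2}\lesssim\frac{e^{\kappa'/|t|}}{|t|}.
\]
{\rm(ii)} For every $\beta\ge\frac12(1+\sqrt{7/6})$ and $E_0\in\R$ there is a solution $u\in C([t_0,0);\Sigma)$ of mass $2M$ and energy $E_0$ with $\|\nabla u(t)\|_{L^2}\sim|t|^{-\beta}$ and $\|xu(t)\|_{L^2}^2\sim|t|$.
\end{theorem}

Thus, already at mass $3M$, the shape of a singularity can evolve with positive entropy. To our knowledge these are the first solutions of an equation of the type \eqref{main} which follow bounded orbits for all time. In Theorem \ref{thm3}(ii) with $E_0<0$, the blowup occurs exactly at the last time allowed by \eqref{virial}.

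The mechanism is tidal. In $\R^n$ one has $\Delta|x|^{-2}=2(4-n)|x|^{-4}$, which is positive for $n=3$. So each bubble sits in a repulsive harmonic potential created by the others. This produces \eqref{hill}, and along its decaying solution the bubbles become point masses exponentially fast.

As in \cite{kmr,wu1,gsw}, we build a very accurate approximate solution and solve for the error backward in time. The main difficulty is the linear estimate. The energy method of those papers localizes the mass of each soliton. Here the solitons stay close and their frequencies $\lambda_j^{-2}$ may differ by exponentially large factors, so the localization errors are too large. We replace the energy by a conserved quadratic form which differs from the mass by a rapidly decaying operator (Lemma \ref{form}). Such forms can be added without cutoffs. The underlying diagonalization is the classical one of Bogoliubov (compare \cite{gs}).

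Our argument uses the pseudo-conformal symmetry and does not cover $\alpha\ne2$. We make no claim about irregular orbits or about the stability of the solutions.

In Section 2 we prove the theorems, assuming Proposition \ref{linear}. That proposition is proved in Section 3. The appendix contains a short proof of the nondegeneracy of $Q$.

\subsection*{Notations}
We write $\la f,g\ra=\re\int f\bar g$, $\|f\|=\|f\|_{L^2}$, $\la y\ra=(1+|y|^2)^{1/2}$ and $\Lambda=\frac32+y\cdot\nabla$. The Schwartz class is $\mathcal S$. Operators on complex functions are real-linear unless they are obviously complex-linear. Constants may depend on the orbit and on the $\ell_j$, and may change from line to line. A quantity is \emph{negligible} if it is $O(e^{-mt})$ for every $m$.

\section{Blowup along an orbit}

The linearized operator at $Q$ is $Lh=L_+\re h+iL_-\im h$, where
\[
L_-=-\Delta+1-V(Q^2),\qquad L_+f=L_-f-2V(Qf)Q .
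\]
Since $Q>0$, we have $L_-\ge0$ and $\ker L_-=\R Q$. Since $Q$ minimizes $E$ at mass $M$, we have $L_+\ge0$ on $Q^\perp$. By Proposition \ref{nondeg}, $\ker L_+$ is spanned by the $\partial_lQ$. The essential spectrum of $L_\pm$ is $[1,\infty)$. By the usual elliptic estimates, $L_\pm^{-1}$ is continuous on $\mathcal S\cap(\ker L_\pm)^\perp$. Let $\rho\in\mathcal S$ be the radial solution of $L_+\rho=|y|^2Q$. Direct computation gives
\begin{equation}\label{algebra}
\begin{gathered}
L_+\Lambda Q=-2Q,\qquad L_-(yQ)=-2\nabla Q,\qquad L_-(|y|^2Q)=-4\Lambda Q,\\
\la Q,\Lambda Q\ra=0,\qquad \la|y|^2Q,\Lambda Q\ra=-2\la\rho,Q\ra=-\|yQ\|^2 .
\end{gathered}
\end{equation}
We also record that, with $y=(x-z_j)/\lambda_j$,
\begin{equation}\label{conj}
\T_j^{-1}(i\partial_t+\Delta)\T_j=i\partial_t+\lambda_j^{-2}\Delta-\dot\gamma_j+\tfrac14|\dot z_j|^2-\tfrac12\lambda_j\ddot z_j\cdot y-\tfrac14\lambda_j\ddot\lambda_j|y|^2 .
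\end{equation}

Taking $z_j=0$, $\gamma_j=0$ and $\lambda_j=r$ in \eqref{conj} gives the lens transform. If $r^3\ddot r=-\omega^2$ and $\dot\tau=r^{-2}$, then
\begin{equation}\label{lens}
u(t,x)=r^{-3/2}e^{i\dot r|x|^2/(4r)}\,\tilde u(\tau,x/r)
\end{equation}
solves \eqref{main} if and only if $\tilde u$ solves
\begin{equation}\label{main2}
i\partial_tu+\Delta u+\tfrac{\omega^2}4|x|^2u+V(|u|^2)u=0 .
\end{equation}
So we first work with \eqref{main2}, and call its time variable $t$.

Let $x(t)$, $t\ge0$, be a bounded solution of \eqref{nbody2} which satisfies \eqref{regular} and $|x_j-x_k|\ge4d>0$. Its velocity is bounded by conservation of energy. Put
\[
q_j(x)=\omega^2+\frac{4M}3\sum_{k\ne j}|x_j-x_k|^{-4},
\]
and choose $\omega<\kappa\le\kappa'$ with $\kappa^2\le q_j(x(t))\le\kappa'^2$. The interval $[-\kappa',-\kappa]$ is backward invariant for $\dot b_j=q_j(x(t))-b_j^2$. Hence this equation has a solution $b_j$ with values in that interval for all $t\ge0$. The decaying solutions of $\ddot\ell_j=q_j\ell_j$ are the multiples of $\exp\int_0^t b_j$. We fix a positive one for each $j$.

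\begin{proposition}\label{prop}
There are a solution $u\in C([t_1,\infty);\Sigma)$ of \eqref{main2} and functions $z_j,\lambda_j,\gamma_j$ such that $|\dot\lambda_j|\lesssim\lambda_j$ and
\[
\Big\|u-\sum_j\T_jQ\Big\|_\Sigma\lesssim e^{-3\kappa t},\qquad
|z-x|+|\dot z-\dot x|+\sum_j\Big|\log\frac{\lambda_j}{\ell_j}\Big|\lesssim e^{-\kappa t/2}.
\]
\end{proposition}

We begin with the profiles. Fix a smooth real function $K$ on $\R^3$ with $K(x)=|x|^{-2}$ for $|x|\ge d$. The parameters are $p=(z,v,a)\in\R^{3N}\times\R^{3N}\times\R^N$ and $\lambda\in\R^N$. Given smooth functions $w_j\in\mathcal S$, $\nu_j\in\R^3$ and $\mu_j\in\R$ of $(p,\lambda)$, we set $W_j=Q+\lambda_j^4w_j$ and
\begin{align*}
\Phi_j(x)&=\tfrac{\omega^2}4|x|^2+\sum_{k\ne j}\int K(x-z_k-\lambda_ky)|W_k(y)|^2\,dy,\\
\phi_j(y)&=\int_0^1(1-s)\nabla^2\Phi_j(z_j+s\lambda_jy)[y,y]\,ds,\\
\pi_j(y)&=\phi_j(y)-\nu_j\cdot y-\mu_j|y|^2 .
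\end{align*}
Let $D$ be differentiation along the vector field
\begin{equation}\label{ode}
\dot z_j=v_j,\quad\dot v_j=2\nabla\Phi_j(z_j)+2\lambda_j\nu_j,\quad\dot a_j=4\mu_j-a_j^2,\quad\dot\lambda_j=a_j\lambda_j .
\end{equation}
A smooth function of $(p,\lambda)$ is \emph{flat} if it vanishes to infinite order on $\{\lambda=0\}$.

\begin{lemma}\label{profile}
One can choose $w_j,\nu_j,\mu_j$ so that the $\mathcal S$-valued functions
\[
R_j=i\lambda_j^2DW_j+\big(\Delta-1+V(|W_j|^2)\big)W_j+\lambda_j^4\pi_jW_j
\]
are flat, and $4\mu_j(p,0)=q_j(z)$ whenever all $|z_j-z_k|>d$.
\end{lemma}

\begin{proof}
We add real unknowns $\delta_j$ and try to solve $R_j=i\lambda_j^4\delta_jW_j$ and $\|W_j\|^2=M$. Dividing by $\lambda_j^4$ and dropping the index $j$, we get
\begin{equation}\label{bordered}
\begin{aligned}
Lw+(\nu\cdot y+\mu|y|^2+i\delta)Q&=\phi Q+i\lambda^2(D+4a)w+\lambda^4\big(\pi w-i\delta w+F\big),\\
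2\la w,Q\ra&=-\lambda^4\|w\|^2,
\end{aligned}
\end{equation}
where $F=V(|w|^2)W+2V(Q\re w)w$. We write this system, for all $j$, as $\mathcal AY=\mathcal F(Y)$ with $Y=(w_j,\nu_j,\mu_j,\delta_j)_j$.

The map $\mathcal A$ does not depend on $(p,\lambda)$, and it has a continuous linear right inverse $\mathcal A^{-1}$. Indeed, let $g\in\mathcal S$ be the right side of the first equation. Choose $\delta$ and $\nu$ so that $\im g-\delta Q\perp Q$ and $\re g-\nu\cdot yQ\perp\nabla Q$. Then put
\[
w=L_+^{-1}(\re g-\nu\cdot yQ)-\mu\rho+iL_-^{-1}(\im g-\delta Q).
\]
As $\la\rho,Q\ra\ne0$, we can choose $\mu$ to satisfy the second equation.

Suppose that $Y-Y'$ vanishes to order $m$ on $\{\lambda=0\}$. Then $\mathcal F(Y)-\mathcal F(Y')$ vanishes to order $m+2$. This is because $Y$ enters $\phi_j$ only through the products $\lambda_k^4w_k$, the other terms carry a factor $\lambda_j^2$, and \eqref{ode} is tangent to $\{\lambda=0\}$. Therefore the Taylor series in $\lambda$ of the iterates $Y^0=0$, $Y^{m+1}=\mathcal A^{-1}\mathcal F(Y^m)$ stabilize. Borel's lemma, which is valid for maps into a Fr\'echet space, gives a smooth $Y$ with the limiting Taylor series. For this $Y$, both $R_j-i\lambda_j^4\delta_jW_j$ and $\|W_j\|^2-M$ are flat. Since $\la R_j,iW_j\ra=\frac12\lambda_j^2D\|W_j\|^2$, it follows that $\lambda_j^4\delta_j$ is flat. Hence so is $R_j$.

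At $\lambda=0$ we have $\phi_j=\frac12\nabla^2\Phi_j(z_j)[y,y]$ and $\la w_j,Q\ra=0$. Pairing \eqref{bordered} with $\Lambda Q$ and using \eqref{algebra}, we find $\mu_j=\frac16\Delta\Phi_j(z_j)$. Since $\Delta|x|^{-2}=2|x|^{-4}$, this is $\frac14q_j(z)$.
\end{proof}

The next lemma is the only place where \eqref{regular} is used.

\begin{lemma}\label{shadow}
The system \eqref{ode} has a solution on some interval $[t_0,\infty)$ with
\[
|z-x|+|v-\dot x|+|a-b|+\sum_j|\log(\lambda_j/\ell_j)|\lesssim e^{-\kappa t/2}.
\]
\end{lemma}

\begin{proof}
On $\{\lambda=0\}$ and near the orbit, the equations for $(z,v)$ reduce to \eqref{nbody2}. Let $\xi=(z-x,v-\dot x)$, $c_j=a_j-b_j$ and $\varrho_j=\log(\lambda_j/\ell_j)$. Let $\dot\xi=\mathbb A(t)\xi$ be the linearization of \eqref{nbody2}. Then \eqref{ode} becomes
\begin{equation}\label{tri}
\dot\xi-\mathbb A\xi=f,\qquad\dot c_j+2b_jc_j-\nabla q_j(x)\cdot(z-x)=g_j,\qquad\dot\varrho_j=c_j .
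\end{equation}
Put $\sigma=\kappa/2$. On the unit ball of $e^{-\sigma t}L^\infty[t_0,\infty)$, the terms $f,g_j$ are $O(e^{-2\sigma t})$. Their pointwise Lipschitz constants in $(\xi,c,\varrho)$ are $O(e^{-\sigma t})$. So the contraction principle applies for large $t_0$, provided the left side of \eqref{tri} has a right inverse from $e^{-3\sigma t/2}L^\infty$ to $e^{-\sigma t}L^\infty$ which is bounded uniformly in $t_0$.

To find it, extend $f$ by zero to $[0,t_0)$ and set
\[
\xi(t)=\sum_l\xi_l(t)\int_{t_l}^t\xi_l^*(s)\cdot f(s)\,ds,
\]
where $t_l=0$ if $\chi_l\le-5\sigma/4$, and $t_l=\infty$ otherwise. The required bound follows from \eqref{regular} with $\delta=\sigma/8$. Since $b_j<0$, the other two equations can be integrated from $t=\infty$ with no loss.
\end{proof}

We evaluate all functions of $(p,\lambda)$ along this solution, and define $\gamma_j$ by
\[
\dot\gamma_j=\lambda_j^{-2}+\tfrac14|v_j|^2+\Phi_j(z_j).
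\]
For large $t$, the functions $w_j$ are bounded in $\mathcal S$, and
\begin{equation}\label{bounds}
\begin{gathered}
e^{-\kappa't}\lesssim\lambda_j\lesssim e^{-\kappa t},\qquad|\dot\lambda_j|\lesssim\lambda_j,\qquad|z_j-z_k|\ge3d,\\
\pi_j(0)=0,\qquad|\nabla\pi_j(0)|+|\nabla^2\pi_j(y)|\lesssim1,\qquad|\nabla^3\pi_j(y)|\lesssim\lambda_j .
\end{gathered}
\end{equation}
Let $U_j=\T_jW_j$, $U=\sum_jU_j$ and $H=-\Delta-\frac{\omega^2}4|x|^2-V(|U|^2)$. By \eqref{conj} and \eqref{ode},
\begin{equation}\label{local}
\begin{gathered}
\T_j^{-1}(i\partial_t-H)\T_j=i\partial_t+H_j+\Theta_j,\\
H_j=\lambda_j^{-2}\big(\Delta-1+V(|W_j|^2)\big)+\lambda_j^2\pi_j .
\end{gathered}
\end{equation}
Here $\Theta_j(y)$ is the value of $V(|U|^2-|U_j|^2)-\sum_{k\ne j}K*|U_k|^2$ at $z_j+\lambda_jy$.

Each $U_k$ is negligible in every Schwartz seminorm on $\{|x-z_k|\ge d\}$, and $|x|^{-2}-K$ is supported in $\{|x|\le d\}$. Hence each derivative of $\Theta_j$ is negligible on $\{\lambda_j|y|\le d\}$ and is $O(e^{Ct})$ everywhere. By Lemma \ref{profile},
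\begin{equation}\label{Weq}
(i\partial_t+H_j)W_j=\lambda_j^{-2}R_j\quad\text{is negligible in }\mathcal S .
\end{equation}
Consequently the residual $\mathcal E=(i\partial_t-H)U$ is negligible in $\Sigma$.

The linearization of \eqref{main2} at $U$ is
\[
\mathcal L\eps=(i\partial_t-H)\eps+2V(\re\bar U\eps)U .
\]
Let $S(t,s)$ be the propagator of $\mathcal L\eps=0$. Proposition \ref{linear} below states that
\begin{equation}\label{key}
\|S(t,s)\|_{L^2\to L^2}\le Ce^{Cs},\qquad t_0\le t\le s .
\end{equation}
Note that the potentials in $\mathcal L$ have size $\lambda_j^{-2}$, so Gronwall's inequality alone gives only a doubly exponential bound.

\begin{proof}[Proof of Proposition \ref{prop}]
Let $F(f,g,h)=V(f\bar g)h$. By the Hardy, Sobolev and Hardy--Littlewood--Sobolev inequalities, $\|F(f,g,h)\|$ is bounded by a constant times the $L^2$ norm of any one argument times the $H^1$ norms of the other two. In particular $F$ is bounded from $\Sigma^3$ to $\Sigma$.

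If $\ddot\varphi=\omega^2\varphi$ and $\varphi$ is real, the operator $J=\varphi(t)\partial_l-\frac i2\dot\varphi(t)x_l$ commutes with $i\partial_t+\Delta+\frac{\omega^2}4|x|^2$. It also satisfies
\[
JF(f,g,h)=F(Jf,g,h)+F(f,Jg,h)+F(f,g,Jh).
\]
So $\mathcal L\eps=0$ implies $\|\mathcal LJ\eps\|\lesssim e^{Ct}\|\eps\|$. Take two independent solutions $\varphi$ and all $l$. Then $\|\eps\|+\sum\|J\eps\|$ is comparable to $\|\eps\|_\Sigma$ up to factors $e^{Ct}$. Hence \eqref{key} and Duhamel's formula give $\|S(t,s)\|_{\Sigma\to\Sigma}\le Ce^{Cs}$ with a larger $C$.

The function $u=U+\eps$ solves \eqref{main2} if
\[
\eps(t)=-\int_t^\infty S(t,s)\,i\big[\mathcal E+V(|\eps|^2)(U+\eps)+2V(\re\bar U\eps)\eps\big](s)\,ds .
\]
We have $\|U\|_\Sigma\lesssim e^{Ct}$, and $\mathcal E$ is negligible. Fix a large $m\ge3\kappa$, and then a large $t_1$. The right side is then a contraction on
\[
\big\{\eps\in C([t_1,\infty);\Sigma):\|\eps(t)\|_\Sigma\le e^{-mt}\big\}.
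\]
Finally, $\|U_j-\T_jQ\|_\Sigma\lesssim\lambda_j^3$. Together with Lemma \ref{shadow} this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
A function $\ell_j$ solves \eqref{hill} if and only if $\ell_j/r$, as a function of $\tau$, solves $\ell''=q_j(X)\ell$. Let $\tilde u$ be given by Proposition \ref{prop} for $X$ and $\ell_j/r$, and define $u$ by \eqref{lens}. This transformation maps $\T_jQ$ to a function of the same form, with $z_j$ and $\lambda_j$ multiplied by $r$ and with a new phase $\gamma_j$.

The positive function $1/r$ solves $f''=\omega^2f$ for $\tau\ge0$. Therefore $|r\dot r|\lesssim1$ and $r+r^{-1}+|\dot r|\lesssim\la\tau\ra e^{\omega\tau}$. So \eqref{lens} increases the $\Sigma$ norm by at most a factor $C\la\tau\ra e^{\omega\tau}$. Since $\kappa>\omega$, the error tends to zero in $\Sigma$, and $\ell_j\to0$. In the original variables the bubbles are separated, and $|\dot z_j|+|\dot\lambda_j|\lesssim1/r=o(\lambda_j^{-1})$. This gives the size of $\|\nabla u\|$, and conservation of mass gives $\|u\|^2=NM$.
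\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
For a bounded orbit, the center of mass and $r$ are constant. So the first assertion follows from Theorem \ref{thm1} after a translation. Condition \eqref{regular} follows from Floquet's theorem for orbits which are periodic modulo rotations. For almost every orbit it follows from Oseledets' theorem \cite{os}.

It remains to find a measure of positive entropy. We use the following results of Montgomery \cite[Proposition 1, Theorems 2 and 4]{mo}. Consider planar three-body orbits with equal masses, $r\equiv1$ and zero angular momentum. Modulo rotations and a change of time, they are the geodesics of a complete surface with three ends. The ends correspond to binary collisions and are asymptotic to flat cylinders. Each collision-free orbit crosses the collinear configurations transversally, infinitely often in both time directions. Recording the middle body at each crossing gives a bi-infinite word in the letters $1,2,3$. Every word which has no equal neighboring letters, and has all three letters in each tail, occurs.

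Among these words, keep those with no block $ijij$. They form a subshift $\mathcal W$ of positive entropy. Suppose a geodesic goes far into an end and returns. Near its deepest point it is close to a closed geodesic of the limiting cylinder, so its word contains a block $ijij$. Hence the orbits with words in $\mathcal W$ have a compact, collision-free, invariant closure. On this set the return map to the collinear configurations is continuous, has bounded return time, and has $\mathcal W$ as a factor. So the flow on this set has positive topological entropy. The variational principle gives the required ergodic measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
For (i), apply \eqref{lens} with $r=|t|$ and $\tau=1/|t|$ to the solution of Theorem \ref{thm2}.

For (ii), let $0<\omega^2\le2M$ and $N=2$. Then \eqref{nbody2} has a solution with $X_1=-X_2$ and $|X_1|^2=\frac12$ which rotates with angular velocity $(2M-\omega^2)^{1/2}$. It is periodic or constant, hence regular. With $r^2=2\omega|t|$ it gives a confined orbit which collides at $t=0$. Equation \eqref{hill} becomes $\ddot\ell=M\ell/(12\omega^2t^2)$. So $\ell_j=|t|^\beta$, where $\beta>1$ and $\beta(\beta-1)=M/(12\omega^2)$. The right side takes every value in $[\frac1{24},\infty)$, which gives the stated range of $\beta$.

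Let $u$ be given by Theorem \ref{thm1}. Then $\|xu(t)\|\to0$ and $\|xu(t)\|^2\gtrsim|t|$. By \eqref{virial}, $\|xu(t)\|^2=-c_0t+8E(u)t^2$ with $c_0>0$. Now apply \eqref{lens} to $u$ with $r=1+ct$ and $\tau=t/(1+ct)$. This preserves the asymptotics at $t=0$ and replaces $8E(u)$ by $8E(u)-c_0c$. A suitable $c$ gives the energy $E_0$.
\end{proof}

\section{Propagation of the error}

This section is devoted to the following estimate.

\begin{proposition}\label{linear}
If $t_0$ is large and $\mathcal L\eps=0$, then $\|\eps(t)\|\le Ce^{Cs}\|\eps(s)\|$ for all $t_0\le t\le s$.
\end{proposition}

We first treat a single ground state. Following Weinstein \cite{we}, let $\Z$ be the real span of
\[
iQ,\quad\Lambda Q,\quad i|y|^2Q,\quad\rho,\quad\partial_lQ,\quad iy_lQ\qquad(l=1,2,3).
\]

\begin{lemma}\label{form}
There is a bounded symmetric operator $B$ on $L^2$ such that
\begin{itemize}
\item[(a)] $\la y\ra^mB$ is bounded for every $m$;
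\item[(b)] $1+B$ vanishes on $\Z$, and $\la(1+B)h,iLh\ra=0$ for $h\in H^2$;
\item[(c)] $\la(1+B)h,h\ra\ge c\|h\|^2-C\sum_f\la h,if\ra^2$, where $c>0$ and $f$ runs over the above basis of $\Z$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathcal X=(i\Z)^\perp$. By \eqref{algebra}, $L^2=\Z\oplus\mathcal X$, and $iL$ preserves both summands. Let $\Pi$ be the projection onto $\mathcal X$ along $\Z$. Then $1-\Pi$ has finite rank and a Schwartz kernel.

The form $\la Lh,h\ra$ is nonnegative on $\mathcal X$. If it vanishes at $h\in\mathcal X$, then $\im h\in\R Q$ and $L_+\re h\in\R Q$. Hence $h\in\Z$, and so $h=0$. Since $L$ is a relatively compact perturbation of $1-\Delta$, we get $\la Lh,h\ra\sim\|h\|_{H^1}^2$ on $\mathcal X\cap H^1$. Therefore
\[
A=\Pi^*L\Pi+(1-\Pi)^*(1-\Pi)
\]
satisfies $\la Ah,h\ra\sim\|h\|_{H^1}^2$ on all of $H^1$. It agrees with $L$ on $\mathcal X\cap H^2$, and $A-L$ has finite rank and a Schwartz kernel. It acts on real and imaginary parts by self-adjoint operators $A_+$ and $A_-$. Moreover $(A_+-A_-)\la y\ra^m$ is bounded for every $m$.

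We use the integral formula for the geometric mean of two operators (see \cite{ka}). Define
\[
X_\pm(s)=(A_\mp+s^2A_\pm^{-1})^{-1},\qquad G_\pm=\frac2\pi\int_0^\infty X_\pm(s)\,ds .
\]
The forms of $A_+$ and $A_-$ are comparable, and inversion reverses the order of positive operators. So $X_\pm(s)$ is comparable, uniformly in $s$, to $A_\mp(A_\mp^2+s^2)^{-1}$. The integral of the latter is $\pi/2$. Thus the integrals converge strongly, $C^{-1}\le G_\pm\le C$, and $\|X_\pm(s)\|\lesssim\la s\ra^{-1}$. On $H^2$ we have
\[
A_-X_+(s)=(1+s^2A_+^{-1}A_-^{-1})^{-1}=X_-(s)A_+ .
\]
Hence $\la G_+f,A_-g\ra=\la A_+f,G_-g\ra$ for real $f,g\in H^2$. If $Gh=G_+\re h+iG_-\im h$, this says that $\la Gh,iAh\ra=0$. Therefore $B=\Pi^*G\Pi-1$ satisfies (b) and (c).

For (a) it suffices, by symmetry, to show that $(G_\pm-1)\la y\ra^m$ is bounded. The two signs are alike. The resolvent identity gives
\begin{equation}\label{Gloc}
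G_+-1=\frac2\pi\int_0^\infty s^2X_+(s)A_+^{-1}\,(A_+-A_-)\,(A_-^2+s^2)^{-1}\,ds .
\end{equation}
From $s^2A_+^{-1}\le X_+(s)^{-1}$ we get $\|sX_+(s)^{1/2}A_+^{-1/2}\|\le1$. Hence $\|s^2X_+(s)A_+^{-1}\|\lesssim\la s\ra^{1/2}$. Commuting with $\la y\ra^m$ and using induction on $m$, we have the standard bound
\[
\big\|\la y\ra^{-m}(A_-\pm is)^{-1}\la y\ra^m\big\|\lesssim\la s\ra^{-1}.
\]
So the integrand in \eqref{Gloc}, multiplied on the right by $\la y\ra^m$, has norm $O(\la s\ra^{-3/2})$. This proves (a).
\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
By density we may assume that $\eps$ takes values in $H^2\cap\la x\ra^{-2}L^2$. This space is preserved by the flow, which justifies the computations below. We write $g=O_w(\delta)$ if $\|\la y\ra^{-m}g\|\lesssim\delta$ for some $m$ independent of $t$. Such errors can be paired with Schwartz functions and, by Lemma \ref{form}(a), with the range of $B$.

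\smallskip
\noindent{\it Step 1: Removing phases and translations.} We decompose
\[
\eps=\eta+\sum_j\T_jZ_j,\qquad Z_j=i\theta_jW_j+\zeta_j\cdot\nabla W_j,\qquad h_j=\T_j^{-1}\eta,
\]
where $\theta_j\in\R$ and $\zeta_j\in\R^3$ are determined by
\begin{equation}\label{orth}
\la h_j,i\rho\ra=0,\qquad\la h_j,yQ\ra=0 .
\end{equation}
The matrix of this linear system tends to an invertible diagonal matrix as $t\to\infty$. So the decomposition exists for large $t$, and $|\theta|+|\zeta|+\|\eta\|\sim\|\eps\|$. Put
\[
\mathsf p_j=\la h_j,i\nabla Q\ra,\quad\mathsf s_j=\la h_j,|y|^2Q\ra,\quad\mathsf d_j=\la h_j,i\Lambda Q\ra,\quad\mathsf m_j=\la h_j,W_j\ra,
\]
and $\N^2=\|\eta\|^2+\mathcal P$, where
\[
\mathcal P=\sum_j\Big(\lambda_j^4\theta_j^2+\lambda_j^2|\zeta_j|^2+\lambda_j^{-2}|\mathsf p_j|^2+\mathsf s_j^2+\lambda_j^{-4}\mathsf d_j^2+\lambda_j^{-8}\mathsf m_j^2\Big).
\]
Then $e^{-Ct}\|\eps\|\lesssim\N\lesssim e^{Ct}\|\eps\|$. It suffices to find $\mathcal G\sim\N^2$ with $|\dot{\mathcal G}|\lesssim\N^2$.

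\smallskip
\noindent{\it Step 2: The equation for $\eta$.} Let $\eps_j=\T_j^{-1}\eps$. In the interaction of two different bubbles we may replace $|x|^{-2}$ by $K$. So, up to an operator of negligible norm on $L^2$,
\[
2V(\re\bar U\eps)U=\sum_j\T_j\big[2\lambda_j^{-2}V(\re\bar W_j\eps_j)W_j+\Psi_jW_j\big],
\]
where
\[
\Psi_j(y)=2\sum_{k\ne j}\int K(z_j+\lambda_jy-z_k-\lambda_ky')\,\re(\bar W_k\eps_k)(y')\,dy' .
\]
Multiplying \eqref{Weq} by $i$, and differentiating it in $y$, we find
\[
(i\partial_t+H_j)Z_j+2\lambda_j^{-2}V(\re\bar W_jZ_j)W_j=-\dot\theta_jW_j+i\dot\zeta_j\cdot\nabla W_j-\lambda_j^2(\zeta_j\cdot\nabla\pi_j)W_j
\]
up to a negligible multiple of $\N$ in $L^2$. The terms $\Theta_jZ_j$ are of the same negligible size, and so are the products $\bar W_j\T_j^{-1}\T_kZ_k$ with $k\ne j$, in $L^1\cap L^2$. Hence \eqref{local} gives
\begin{equation}\label{etaeq}
\partial_t\eta=-iH\eta+i\sum_j\T_jS_j+\mathcal R,
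\end{equation}
where $\|\mathcal R\|$ is a negligible multiple of $\N$, and
\begin{equation}\label{Sj}
\begin{gathered}
S_j=\big(2\lambda_j^{-2}V(\re\bar W_jh_j)-\dot\theta_j+\Xi_j\big)W_j+i\dot\zeta_j\cdot\nabla W_j,\\
\Xi_j=\Psi_j-\lambda_j^2\zeta_j\cdot\nabla\pi_j .
\end{gathered}
\end{equation}

Next we estimate the real function $\Xi_j$. Up to negligible terms,
\[
\re(\bar W_k\eps_k)=\re(\bar W_kh_k)+\tfrac12\zeta_k\cdot\nabla|W_k|^2 .
\]
The phase $\theta_k$ has dropped out, and integrating the last term by parts in $\Psi_j$ gains a factor $\lambda_k$. So $|\nabla^m\Psi_j|\lesssim\lambda_j^m\N$. Together with \eqref{bounds} and $|\zeta_j|\le\lambda_j^{-1}\N$, this yields
\begin{equation}\label{Xi}
\Xi_j(y)=\Xi_j^0+\Xi_j^1\cdot y+O(\lambda_j^2\N|y|^2),\qquad|\Xi_j^0|\lesssim\N,\qquad|\Xi_j^1|\lesssim\lambda_j\N .
\end{equation}

Now apply $\T_j^{-1}$ to \eqref{etaeq}. Let $\mathcal M=\N+|\dot\theta|+|\dot\zeta|$. The terms $\Theta_jh_j$ and $\T_j^{-1}\T_kS_k$, $k\ne j$, have $L^2$ norm $O(e^{Ct}\mathcal M)$. On $\{\lambda_j|y|\le d\}$ they are negligible multiples of $\mathcal M$. Since $\lambda_j\lesssim e^{-\kappa t}$, we obtain for every $m$
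\begin{equation}\label{heq}
\partial_th_j=iH_jh_j+iS_j+O_w(e^{-mt}\mathcal M).
\end{equation}
Differentiating \eqref{orth} and using \eqref{heq} gives $|\dot\theta_j|+|\dot\zeta_j|\lesssim\lambda_j^{-2}\N+e^{-mt}\mathcal M$. Summing in $j$ gives $\mathcal M\lesssim e^{Ct}\N$, and then
\begin{equation}\label{thetadot}
|\dot\theta_j|+|\dot\zeta_j|\lesssim\lambda_j^{-2}\N .
\end{equation}
Since $W_j-Q=O(\lambda_j^4)$ in $\mathcal S$, we conclude from \eqref{Sj}--\eqref{thetadot} that
\begin{align}
iS_j&=2i\lambda_j^{-2}V(Q\re h_j)Q+n_j+O_{L^2}(\lambda_j^2\N),\label{Sapprox}\\
\partial_th_j&=-i\lambda_j^{-2}Lh_j+n_j+O_w(\lambda_j^2\N),\label{happrox}
\end{align}
where
\[
n_j=i(\Xi_j^0-\dot\theta_j)Q-\dot\zeta_j\cdot\nabla Q+i\,\Xi_j^1\cdot yQ\in\Z .
\]

\smallskip
\noindent{\it Step 3: The finite dimensional part.} We drop the index $j$. By \eqref{Sj}, $\la iS,W\ra=0$. Since $H_j$ is symmetric and complex-linear, \eqref{Weq} and \eqref{heq} give $|\dot{\mathsf m}|\lesssim\lambda^4\N$. We also have
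\[
|\la h,Q\ra|\le|\mathsf m|+C\lambda^4\|\eta\|\lesssim\lambda^4\N .
\]
Pair \eqref{happrox} in turn with $i\Lambda Q$, $|y|^2Q$, $i\nabla Q$ and $yQ$. By \eqref{algebra} and \eqref{orth}, up to errors $O(\lambda^2\N)$,
\[
\dot{\mathsf d}=2\lambda^{-2}\la h,Q\ra,\qquad\dot{\mathsf s}=-4\lambda^{-2}\mathsf d,\qquad\dot{\mathsf p}=-\tfrac M2\Xi^1,\qquad\tfrac M2\dot\zeta=2\lambda^{-2}\mathsf p .
\]
Combining these with \eqref{Xi} and \eqref{thetadot}, we get
\[
\lambda^2|\dot\theta|+\lambda|\dot\zeta|+\lambda^{-1}|\dot{\mathsf p}|+|\dot{\mathsf s}|+\lambda^{-2}|\dot{\mathsf d}|+\lambda^{-4}|\dot{\mathsf m}|\lesssim\N .
\]
As $|\dot\lambda|\lesssim\lambda$, it follows that $|\dot{\mathcal P}|\lesssim\N^2$.

\smallskip
\noindent{\it Step 4: The modified mass.} Let $\mathcal Q=\|\eta\|^2+\sum_j\la Bh_j,h_j\ra$. The operator $H$ does not contribute to $\frac d{dt}\|\eta\|^2$. Also $\la iL_-h,h\ra=0$ for complex $h$. So \eqref{etaeq} and \eqref{Sapprox} give
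\[
\frac12\frac d{dt}\|\eta\|^2=\sum_j\la h_j,-i\lambda_j^{-2}Lh_j+n_j\ra+O(\N^2).
\]
By \eqref{happrox} and Lemma \ref{form}(a),
\[
\frac12\frac d{dt}\la Bh_j,h_j\ra=\la Bh_j,-i\lambda_j^{-2}Lh_j+n_j\ra+O(\N^2).
\]
The main terms cancel by Lemma \ref{form}(b). Hence $|\dot{\mathcal Q}|\lesssim\N^2$.

It remains to check coercivity. We may take $c\le1$ in Lemma \ref{form}(c). Let $h_j^\flat$ be the restriction of $h_j$ to $\{\lambda_j|y|\le d\}$. These sets correspond to disjoint balls in $x$, so $\sum_j\|h_j^\flat\|^2\le\|\eta\|^2$. By \eqref{orth} and the definition of $\mathcal P$, each pairing $\la h_j,if\ra$ in Lemma \ref{form}(c) is $O(\mathcal P^{1/2})+o(1)\|\eta\|$. Applying Lemma \ref{form}(a) and (c) to $h_j^\flat$, we get
\[
\la Bh_j,h_j\ra\ge(c-1)\|h_j^\flat\|^2-C\mathcal P-o(1)\|\eta\|^2 .
\]
Thus $\mathcal Q\ge\frac c2\|\eta\|^2-C\mathcal P$ for large $t$. For a large constant $C_0$, the functional $\mathcal G=\mathcal Q+C_0\mathcal P$ therefore satisfies $\mathcal G\sim\N^2$ and $|\dot{\mathcal G}|\lesssim\mathcal G$. Gronwall's inequality finishes the proof.
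\end{proof}

\section{Appendix}

Nondegeneracy of the mass-critical Hartree ground state is due to Krieger, Lenzmann and Rapha\"el \cite{klr} in $\R^4$. For other dimensions see the recent work of Gu and Yang \cite{gy}. To keep the paper self-contained we prove the case that we use. The nonradial part is the usual Perron--Frobenius argument, and the radial part adapts the nodal domain method of Frank and Lenzmann \cite{frl}.

\begin{proposition}\label{nondeg}
The kernel of $L_+$ in $L^2(\R^3)$ is spanned by $\partial_1Q$, $\partial_2Q$, $\partial_3Q$.
\end{proposition}

\begin{proof}
Let $\phi\in\ker L_+$ be real and orthogonal to $\nabla Q$. Let $y\mapsto y^*$ be the reflection in a plane $e^\perp$. We have $|x-y|^{-2}>|x-y^*|^{-2}$ for $x,y$ on the same side of the plane. So the Perron--Frobenius theorem applies to $L_+$ on odd functions. Since $e\cdot\nabla Q$ has one sign on a half-space, it spans the odd part of the kernel. Hence $\phi$ is even under every such reflection, that is, radial.

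Suppose $\phi\ne0$, and let $\sigma=Q\phi\in\mathcal S$. From $L_+\Lambda Q=-2Q$ and $L_+Q=-2V(Q^2)Q$ we get
\[
\int\sigma=\int V(Q^2)\sigma=0 .
\]
Since $V(Q^2)$ is strictly decreasing in $|x|$, the function $\phi$ changes sign at least twice. We may assume that it has the signs $+,-,+$ at radii $0<r_1<r_2<r_3$.

Let $\Psi(x,s)=(|\cdot|^2+s^2)^{-1}*\sigma$ for $s\ge0$. It is harmonic in $\R^4_+$, and $-\partial_s\Psi(\cdot,0)=2\pi^2\sigma$. On $H^1(\R^3)\times\dot H^1(\R^4_+)$ consider the quadratic form
\[
\mathfrak q(f,F)=\la L_-f,f\ra-4\int Qf\,F(\cdot,0)\,dx+\pi^{-2}\int_{\R^4_+}|\nabla F|^2 .
\]
Minimizing in $F$ shows that $\mathfrak q(f,F)\ge\la L_+f,f\ra$. Equality holds only if $F$ is harmonic and $-\partial_sF(\cdot,0)=2\pi^2Qf$. The pair $Y=(\phi,\Psi)$ lies in the kernel of the associated bilinear form $\mathfrak b$.

Define a continuous function $\Gamma$ on $\{(r,s):r>0,\ s\ge-1\}$, with $r=|x|$, as follows. It equals $\Psi$ for $s\ge0$, equals $\phi$ for $s=-1$, and is affine in $s$ in between. Restricting $\phi$ and $\Psi$ to a nodal domain of $\Gamma$ gives a nonzero pair in the form domain. If $\phi(r)$ and $\Psi(r,0)$ have the same sign, then $(r,-1)$ and $(r,0)$ lie in the same nodal domain. So $\mathfrak b\ge0$ on two pairs which come from disjoint unions of nodal domains.

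We claim that $\Gamma$ has only two nodal domains. If not, fix one which meets $\{s>0\}$. Let $Y_1,Y_2$ be the pairs of two others, and let $Y_3=Y-Y_1-Y_2$. Choose $(c_1,c_2)\ne0$ so that $(f,F)=c_1Y_1+c_2Y_2$ has $f\perp Q$, and put $c_3=0$. Since $\mathfrak b(Y,Y_j)=0$,
\[
0\le\la L_+f,f\ra\le\mathfrak q(f,F)=-\sum_{j<k}(c_j-c_k)^2\,\mathfrak b(Y_j,Y_k)\le0 .
\]
So $F$ is harmonic. It vanishes on an open set, hence $F=0$ and then $f=0$. This is impossible, and the claim follows.

By the claim, an arc in $\{\Gamma>0\}$ joins $(r_1,-1)$ to $(r_3,-1)$. It separates $(r_2,-1)$ from infinity, so the connected set $\{\Gamma<0\}$ is bounded. On the other hand, $\sigma$ is radial and has mean zero. Therefore $\Psi(\cdot,s)$ is integrable, and its Fourier transform $Ce^{-s|\xi|}|\xi|^{-1}\hat\sigma(\xi)$ vanishes at $\xi=0$ but not identically. Thus $\Psi(\cdot,s)$ takes negative values for every $s>0$. This contradiction shows that $\phi=0$.
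\end{proof}

\begin{thebibliography}{99}

\bibitem{chkl} Y. Cho, G. Hwang, S. Kwon and S. Lee, \emph{On finite time blowup for the mass-critical Hartree equations}, arXiv:1208.2302.

\bibitem{frl} R. L. Frank and E. Lenzmann, \emph{Uniqueness of non-linear ground states for fractional Laplacians in $\R$}, Acta Math. 210 (2013).

\bibitem{fl} J. Fr\"ohlich and E. Lenzmann, \emph{Blowup for nonlinear wave equations describing boson stars}, Comm. Pure Appl. Math. 60 (2007).

\bibitem{gl} R. T. Glassey, \emph{On the blowing up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations}, J. Math. Phys. 18 (1977).

\bibitem{gsw} J. G\'omez, T. Schmid and Y. Wu, \emph{Multisoliton solutions and blow up for the $L^2$-critical Hartree equation}, arXiv:2501.18398.

\bibitem{gs} P. Grech and R. Seiringer, \emph{The excitation spectrum for weakly interacting bosons in a trap}, Comm. Math. Phys. 322 (2013).

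\bibitem{gy} G. Gu and Z. Yang, \emph{Ground state uniqueness and quantitative stability for the mass-critical Hartree equation}, arXiv:2611.01013.

\bibitem{klr} J. Krieger, E. Lenzmann and P. Rapha\"el, \emph{On stability of pseudo-conformal blowup for $L^2$-critical Hartree NLS}, Ann. Henri Poincar\'e 10 (2009).

\bibitem{kmr} J. Krieger, Y. Martel and P. Rapha\"el, \emph{Two-soliton solutions to the three-dimensional gravitational Hartree equation}, Comm. Pure Appl. Math. 62 (2009).

\bibitem{ka} F. Kubo and T. Ando, \emph{Means of positive linear operators}, Math. Ann. 246 (1980).

\bibitem{mmz} Z. Ma, C. Miao and J. Zheng, \emph{Classification of minimal-mass blowup solutions to the mass-critical Hartree equation at the $L^2$-critical level}, arXiv:2610.15460.

\bibitem{mr} Y. Martel and P. Rapha\"el, \emph{Strongly interacting blow up bubbles for the mass critical nonlinear Schr\"odinger equation}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

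\bibitem{mo} R. Montgomery, \emph{Fitting hyperbolic pants to a three-body problem}, Ergodic Theory Dynam. Systems 25 (2005). Numbering as in arXiv:math/0405014.

\bibitem{mvs} V. Moroz and J. Van Schaftingen, \emph{Groundstates of nonlinear Choquard equations: existence, qualitative properties and decay asymptotics}, J. Funct. Anal. 265 (2013).

\bibitem{os} V. I. Oseledets, \emph{A multiplicative ergodic theorem. Lyapunov characteristic numbers for dynamical systems}, Trans. Moscow Math. Soc. 19 (1968).

\bibitem{sw} T. Schmid and Y. Wu, \emph{On soliton clusters and collision blow up for the $L^2$-critical Hartree equation}, arXiv:2606.30640.

\bibitem{we} M. I. Weinstein, \emph{Modulational stability of ground states of nonlinear Schr\"odinger equations}, SIAM J. Math. Anal. 16 (1985).

\bibitem{wu1} Y. Wu, \emph{Existence of multisoliton solutions of the gravitational Hartree equation in three dimensions}, arXiv:2407.18686.

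\bibitem{wu2} Y. Wu, \emph{Finite-time stability of two-soliton solutions of the Hartree equation with elliptic trajectories}, arXiv:2607.01806.

\end{thebibliography}

\end{document}
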